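\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Pic}{\mathrm{Pic}}
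\newcommand{\Spec}{\mathrm{Spec}}

\begin{document}
\title[Cylinders and a Lefschetz theorem for zero-cycles]{Cylinders in Mori Fiber Spaces:\\ a Lefschetz theorem for zero-cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth ample divisor in a smooth projective variety $V$ of characteristic zero. We prove that if $X$ contains a cylinder which is polar for its normal bundle, then $X$ and $V$ have the same Chow group of zero-cycles over every field. This gives an obstruction to cylinders which applies to rational Fano varieties of any dimension. We deduce that a smooth intersection of two quadrics of dimension at least three contains a cylinder if and only if it contains a line over the base field. More generally, we determine the Fano varieties of dimension $n\geq3$ and index at least $n-1$ which contain a cylinder, over any field over which a generator of their geometric Picard group is defined.
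\end{abstract}

\maketitle

\section*{Introduction}

Let $k$ be a field of characteristic zero. A \emph{cylinder} in a $k$-variety is a nonempty open subset of the form $Z\times\A^1_k$, and an $\A^r$-\emph{cylinder} is one of the form $Z\times\A^r_k$. Cylinders in projective varieties govern the additive group actions on their affine cones \cite{KPZ13}, and the Minimal Model Program directs the search for them to Mori Fiber Spaces. A cylinder in such a space is \emph{vertical} when its affine lines lie in the fibers. Vertical cylinders exist exactly when the generic fiber contains a cylinder over the function field of the base \cite{DK18}. The basic problem is thus to decide which Fano varieties of Picard number one over an arbitrary field contain a cylinder.

Dubouloz and Kishimoto solved this problem for smooth del Pezzo surfaces \cite{DK18} and for the forms of the quintic del Pezzo threefold, all of which contain an $\A^2$-cylinder \cite{DK19}. Many further cylinders have since been constructed: in quintic del Pezzo varieties \cite{DKM}, in Mukai varieties \cite{KP21} and, over closed fields, in prime Fano threefolds of genus $9$ and $10$ \cite{Vir26} and in intersections of two quadrics \cite{PZ16,ST25}. Much less is known in the opposite direction. The obstructions discussed in the surveys \cite{CPPZ,DKKW} come essentially from irrationality or from the singularities of anticanonical divisors. The latter method handles del Pezzo surfaces of low degree \cite{KPZ14,CPW16}. Neither has decided whether a rational smooth cubic fourfold can contain a cylinder, a question raised in \cite{CPPZ}.

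The obstruction found here comes from the varieties which contain the given one as a divisor. It also applies to open subsets ruled by punctured lines.

\begin{defn*}
Let $N$ be an ample line bundle on a smooth projective variety $X$ and let $\GG$ be either $\A^1_k$ or $\GG_{m,k}$. An $N$-\emph{polar $\GG$-cylinder} is an open subset $X_f=\{f\neq0\}$, where $0\neq f\in H^0(X,N^{\otimes m})$ and $m\geq1$, which is isomorphic to $Z\times\GG$ for some variety $Z$.
\end{defn*}

If $\Pic(X)$ has rank one, every open subset $Z\times\GG$ becomes $N$-polar after shrinking $Z$ to an affine variety, since its complement is then a divisor.

\begin{thmA}
Let $V$ be a smooth projective $k$-variety and let $X\subset V$ be a smooth geometrically connected divisor with ample normal bundle $N$. If $X$ contains an $N$-polar $\A^1$-cylinder or $\GG_m$-cylinder, then the push-forward
\[
\CH_0(X_K)\longrightarrow\CH_0(V_K)
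\]
is an isomorphism for every field extension $K$ of $k$.
\end{thmA}

Chow groups have integral coefficients here, and the applications rest entirely on torsion. For instance, a cylindrical hypersurface of dimension at least three has a zero-cycle of degree one, by taking $V$ to be the ambient projective space. One gains much more by choosing $V$ over a field larger than $k$, even when $k=\mathbb{C}$.

\begin{thmB}
Let $X=\{F_1=\cdots=F_c=0\}\subset\PP^{n+c}_k$ be a smooth complete intersection of dimension $n\geq3$, with $c\geq1$ and all $\deg F_j\geq2$. Suppose that $X$ contains an open subset $Z\times\A^1_k$ or $Z\times\GG_{m,k}$. Then:
\begin{enumerate}
\item[(i)] all the $F_j$ are quadratic;
\item[(ii)] the form $F_1+\chi_2F_2+\cdots+\chi_cF_c$ vanishes on a $c$-dimensional vector subspace over $k(\chi_2,\ldots,\chi_c)$, and $X$ carries a $(c-1)$-dimensional cycle of odd degree;
\item[(iii)] $\deg:\CH_0(X_K)\to\ZZ$ is an isomorphism for every extension $K$ of $k$.
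\end{enumerate}
\end{thmB}

For $c\leq2$ these conditions are also sufficient. This gives a complete answer to the basic problem in the class of Fano varieties to which the quintic threefold belongs, in every dimension.

\begin{thmC}
Let $X$ be a smooth Fano $k$-variety of dimension $n\geq3$. Assume that $\Pic(X_{\overline k})$ is generated by an ample class $H\in\Pic(X)$ and that $-K_X=\iota H$ with $\iota\geq n-1$. The following are equivalent:
\begin{enumerate}
\item[(a)] $X$ contains an $\A^{n-1}$-cylinder;
\item[(b)] $X$ contains a cylinder;
\item[(c)] $X$ contains an open subset $Z\times\GG_{m,k}$;
\item[(d)] $X$ is $\PP^n_k$, a quadric with a $k$-point, an intersection of two quadrics containing a line defined over $k$, or a quintic del Pezzo variety.
\end{enumerate}
\end{thmC}

For intersections of two quadrics of dimension three, the existence of a line is also the criterion for rationality \cite{HT21,BW23}. In dimension four the two criteria differ (Example \ref{exa:real}). The consequence of Theorem C for Mori Fiber Spaces over curves is Corollary \ref{cor:curve}. We do not know whether the conditions of Theorem B are sufficient when $c\geq3$, and our results leave open the case of forms of prime Fano threefolds.

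The proof of Theorem A goes as follows. The cylinder yields a ruled variety $W$ which contains $X$ with normal bundle $N^{-1}$, and whose ruling contracts $X$. We glue $V$ and $W$ along $X$. Exactly one curve of the ruling passes through a general point of $W$, and we show that the count remains equal to one when the point crosses $X$ into $V$. The union need not be smoothable, so the count has to be virtual \cite{BF97}. Counting curves on such unions is the idea behind the degeneration formula in Gromov--Witten theory \cite{Li01,AF16}. That theory has rational coefficients, which would erase the obstruction. In symplectic geometry, integer-valued counts were proposed by Fukaya and Ono \cite{FO01} and constructed by Bai and Xu \cite{BX22}. We obtain the integrality we need algebraically, by flattening a Galois cover of a space of stable maps. The zero-cycles used for Theorem B are detected by specialization, in the spirit of \cite{Vo15,CTP16}.

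Section \ref{sec:1} collects the facts we use on cycles and quadratic forms. In Section \ref{sec:2} we construct $W$ and embed the glued variety into a suitable ambient space. The main work is in Section \ref{sec:3}, where the count is carried out and Theorem A is proved. Section \ref{sec:4} derives Theorems B and C.

\section{\label{sec:1}Zero-cycles and quadratic forms}

All fields have characteristic zero, and varieties are geometrically integral. We refer to \cite{Fu98} for intersection theory.

\subsection{\label{subsec:corr}Correspondences and specialization}

Let $V$ and $W$ be smooth projective varieties. A class $\Theta\in\CH_{\dim V}(V\times W)$ induces a homomorphism $\Theta_*:\CH_0(V)\to\CH_0(W)$. Zero-cycles on $V$ can be moved off any proper closed subset, so $\Theta_*$ depends only on the \emph{generic fiber} of $\Theta$, which is a class in $\CH_0(W_{k(V)})$. If $i:X\hookrightarrow V$ is a smooth divisor, then $\Theta_*\circ i_*=(i^!\Theta)_*$, where $i^!\Theta$ is the intersection of $\Theta$ with $X\times W$. Recall also that $\CH_0$ is unchanged by a purely transcendental extension of the base field.

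Let $\mathcal{U}$ be a separated scheme of finite type over $\kappa[[\tau]]$, not necessarily proper. Taking closures and then special fibers defines a specialization homomorphism from $\CH_0$ of the generic fiber of $\mathcal{U}$ to $\CH_0$ of its special fiber \cite[\S20.3]{Fu98}.

\subsection{\label{subsec:gysin}Gysin maps}

Let $M\subset B$ be a closed subscheme with ideal $I$. Let $\cE$ be a vector bundle of rank $r$ on $M$ with a surjection $\cE^\vee\to I/I^2$. For any $B''\to B$, the normal cone of $M''=M\times_BB''$ in $B''$ then embeds into the pull-back of $\cE$. Specializing to this cone and intersecting with the zero section gives
\[
\sigma:\CH_d(B'')\longrightarrow\CH_{d-r}(M'').
\]
These maps commute with proper push-forward, with flat pull-back and with intersection with Cartier divisors; see \cite[Chapters 6 and 17]{Fu98} and \cite[Theorems 4.1 and 4.3]{Ma12}. If $M$ and $B$ are smooth and $M$ has codimension $r$, then $\sigma[B]=[M]$.

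\subsection{\label{subsec:forms}Quadratic forms}

By Springer's theorem, every closed point of an anisotropic projective quadric has even degree. If $q$ is anisotropic over $K$, then $q\perp\langle t_1,\ldots,t_m\rangle$ is anisotropic over $K(t_1,\ldots,t_m)$. See \cite{EKM} for both facts. The next result is due to Amer \cite{Am76}, see also \cite{Leep}. As his thesis is hard to find, we recall a proof by reflections in the manner of Brumer \cite{Br78}.

\begin{lem}\label{lem:Amer}
Let $f,g$ be quadratic forms on a $k$-vector space. If $q=f+tg$ vanishes on an $m$-dimensional subspace over $k(t)$, then $f$ and $g$ vanish on a common $m$-dimensional subspace over $k$.
\end{lem}

\begin{proof}
Among all polynomial bases $u_i=b_it^{e_i}+b_i't^{e_i-1}+\cdots$ of all such subspaces, choose one with $\sum e_i$ minimal. A linear relation among the $b_i$ would allow us to lower one of the $e_i$, so the $b_i$ are independent. Clearly $g$ vanishes on their span.

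Suppose that $f(b)\neq0$ for some $b=\sum\lambda_ib_i$, and put $b'=\sum\lambda_ib'_i$. We use the same letter for a quadratic form and its bilinear form. From $q(\sum\lambda_it^{-e_i}u_i)=0$ we get $f(b)+2g(b,b')=0$. Since $q(b)=f(b)$, the reflection $u\mapsto u-2q(u,b)b/f(b)$ preserves $q$. It sends $u_i$ to a polynomial vector of degree at most $e_i$, in which the coefficient of $t^{e_i}$ is
\[
c_i=b_i-2\bigl(f(b_i,b)+g(b_i',b)\bigr)b/f(b).
\]
Then $\sum\lambda_ic_i=0$, which contradicts minimality.
\end{proof}

\section{\label{sec:2}A normal crossing variety attached to a cylinder}

In this section and the next one, $X\subset V$ and $N$ are as in Theorem A, and $n=\dim X$.

\subsection{A ruled completion of the dual normal bundle}

The construction below is a variant of the passage from polar cylinders to cylinders in affine cones \cite{KPZ13}.

\begin{lem}\label{lem:cap}
There exist a smooth projective variety $W$ containing $X$ as a divisor with normal bundle $N^{-1}$, a retraction $p:W\to X$, a morphism $\rho:W\to\PP^l$ and a prime divisor $E\subset W$ disjoint from $X$, with the following properties:
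\begin{enumerate}
\item[(a)] $\rho(X)$ is a $k$-point $o$;
\item[(b)] over a smooth dense open subset $S^\circ$ of $\rho(W)\setminus\{o\}$, the open set $W^\circ=\rho^{-1}(S^\circ)$ is isomorphic to $S^\circ\times\PP^1$, with $E\cap W^\circ=S^\circ\times\{\infty\}$;
\item[(c)] every ample line bundle on $X$ has a positive power which extends to an ample line bundle on $W$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Y=\Spec_X(\bigoplus_{j\geq0}N^{\otimes j})$ be the total space of $N^{-1}$, with zero section $X$. Let $X_f\simeq Z\times\GG$ be the given open subset. The variety $Z$ is smooth and affine, and replacing it by a principal open subset preserves polarity. As $\Pic(Z\times\GG)=\Pic(Z)$, we may assume that $N$ is trivial on $X_f$.

View $f$ as a function on $Y$. Then $Y_f\simeq Z\times\GG\times\GG_m$ is affine with ring $\cO(Y)_f$. Let $t$ and $\lambda$ be the coordinates on the last two factors. The unit $f$ equals $f_0t^a\lambda^m$ with $f_0\in\cO(Z)^\times$, and $a=0$ if $\GG=\A^1$. After a monomial change of the coordinates $(t,\lambda)$ when $\GG=\GG_m$, we obtain in both cases
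\[
Y_f\simeq S\times\GG,\qquad S=Z\times\GG_m,\qquad f\in\cO(S)^\times .
\]
Choose generators $s_2,\ldots,s_l$ of the algebra $\cO(S)$, and $e$ so large that $f^es_i\in f\cO(Y)$ for all $i$. The morphism $\rho_0=(f,f^es_2,\ldots,f^es_l):Y\to\A^l$ sends $\{f=0\}\supset X$ to the origin $o$. On $Y_f$ it is the projection to $S$ followed by a closed embedding into $\GG_m\times\A^{l-1}$.

Complete $Y$ to a $\PP^1$-bundle $\overline Y$ over $X$ by adding a section $X_\infty$. Let $W\to\overline Y$ be a sequence of smooth blow-ups with centers outside $Y$ which turns $\rho_0$ into a morphism $\rho:W\to\PP^l$. Let $p$ be the projection to $X$. The generic fiber of $W\to\rho(W)$ is a regular complete curve containing $\GG_{k(S)}$ as a dense open subset, so it is $\PP^1_{k(S)}$. Its point $t=\infty$ does not lie in $\rho_0^{-1}(S)=Y_f$. The closure $E$ of this point is therefore disjoint from $Y$. This proves (a) and (b).

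If $A$ is ample on $X$, then $X_\infty$ plus a large multiple of the pull-back of $A$ is ample on $\overline Y$. A large multiple of its pull-back to $W$ becomes ample after subtracting a suitable exceptional divisor. These corrections are supported away from $X$, whence (c).
\end{proof}

\subsection{\label{subsec:ambient}The glued variety and its ambient space}

Let $T=V\cup_XW$ be obtained by gluing $V$ and $W$ along $X$ \cite{Fe03}. Line bundles on $V$ and $W$ with isomorphic restrictions to $X$ glue to a line bundle on $T$. In particular, $T$ is projective by Lemma \ref{lem:cap}(c). We extend $\rho$ to $T$ by sending $V$ to $o$. Note that $E$ is a Cartier divisor on $T$.

The bundles $\cO_V(X)$ and $\cO_W(-X)$ both restrict to $N$ on $X$, so they glue to a line bundle $L$. Let $u\in H^0(T,L)$ be the canonical section on $V$ and zero on $W$. Let $v\in H^0(T,L^{-1})$ be zero on $V$ and the canonical section on $W$. Then
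\[
V=\{v=0\},\qquad W=\{u=0\},\qquad uv=0 .
\]
Choose a very ample $A$ on $T$ such that $A\otimes L$ is also very ample. The linear systems of $A\otimes L$ and $A$, together with $\rho$, embed $T$ into $\Gamma=\PP^a\times\PP^b\times\PP^l$. The bundle $L$ is the restriction of $\cO_\Gamma(1,-1,0)$, which we again denote by $L$.

Let $P$ be the total space of $L\oplus L^{-1}$ over $\Gamma$, with tautological sections $u$ and $v$. Their product is a function $\varepsilon=uv$ on $P$. The two sections constructed above embed $T$ as a closed subscheme of $P_0=\{\varepsilon=0\}$. Thus $P_0$ comes with a smoothing, whether or not $T$ has one.

\begin{lem}\label{lem:normal}
Let $J$ be the ideal of $T$ in $P_0$. Then $J/J^2$ is locally free, and its dual $\cN$ is globally generated.
\end{lem}

\begin{proof}
Let $\widetilde\Gamma\to\Gamma$ be the $\GG_m$-torsor trivializing $L$. The pull-back of $P_0$ to $\widetilde\Gamma$ is $\widetilde\Gamma\times\Delta$, where $\Delta=\{uv=0\}\subset\A^2$. The pull-back $\widetilde T$ of $T$ is smooth over $\Delta$. Indeed, in a local trivialization of $L$ this map reads $(x,\lambda)\mapsto(\lambda u(x),\lambda^{-1}v(x))$. Away from $X$ it is smooth because of the variable $\lambda$. Near $X$ it is smooth because $u$ and $v$ are local equations of $X$ in the two branches of $T$.

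Hence $\widetilde T\subset\widetilde\Gamma\times\Delta$ is an embedding of smooth $\Delta$-schemes. It is regular, and its normal bundle is a $\GG_m$-equivariant quotient of the tangent bundle of $\widetilde\Gamma$. The variety $\widetilde\Gamma$ is homogeneous under $\mathrm{GL}_{a+1}\times\mathrm{GL}_{b+1}\times\mathrm{GL}_{l+1}\times\GG_m$, whose action commutes with the structure group. So its tangent bundle is generated by $\GG_m$-invariant vector fields. Their images descend to sections which generate $\cN$.
\end{proof}

\section{\label{sec:3}Moving the ruling across the double locus}

\subsection{Rational curves in the ambient space}

Let $\overline P$ be the $\PP^2$-bundle over $\Gamma$ which completes $P$. The open subset $P^\circ=\{v\neq0\}$ of $P$ is isomorphic to $\widetilde\Gamma\times\A^1$, the second coordinate being $\varepsilon$. It contains $W\setminus X$ as a closed subvariety of $\widetilde\Gamma\times\{0\}$.

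Let $\mathfrak{M}$ be the stack of two-pointed stable maps of genus zero to $\overline P$, in the numerical class of a fiber $C$ of $W^\circ\to S^\circ$. It is a proper Deligne--Mumford stack with projective coarse space \cite{BM96,FP97,AO01}. The closed embeddings of a smooth curve into $P^\circ$ form an open substack of $\mathfrak{M}$. They have no automorphisms, so this substack is also an open subscheme of the coarse space. It is smooth because the tangent bundle of $P^\circ$ is globally generated. It is a product with $\A^1$ because $\varepsilon$ is constant on each curve.

The fibers of $W^\circ\to S^\circ$ with two distinct marked points are parametrized by the smooth variety
\[
M^\circ=(W^\circ\times_{S^\circ}W^\circ)\setminus\text{diagonal},
\]
of dimension $n+2$. Let $B^\circ$ be the connected component of the above open subscheme which contains $M^\circ$, and let $B^\circ_0\subset B^\circ$ be the smooth divisor $\{\varepsilon=0\}$. Put $r=h^0(C,\cN|_C)$. The normal bundle of $C$ in $W$ is trivial of rank $n$, so
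\begin{equation}\label{eq:dim}
\dim B^\circ_0=n+2+r .
\end{equation}
Let $\overline B$ be the closure of $B^\circ$ in the coarse space. It carries two evaluation maps $\ev_1,\ev_2:\overline B\to\overline P$, but in general no universal curve. The next lemma supplies a substitute.

\begin{lem}\label{lem:flat}
There exist a smooth projective integral scheme $B$ with a birational morphism $g:B\to\overline B$, a finite flat morphism $\nu:B'\to B$, a two-pointed stable map $(\cC\to B',\ \varphi:\cC\to\overline P)$ with classifying morphism $g\circ\nu$, and a finite group $G$ acting compatibly on $\cC$ and $B'$, such that:
\begin{enumerate}
\item[(a)] $\nu$ and $\varphi$ are $G$-invariant, and $(\nu_*\cO_{B'})^G=\cO_B$;
\item[(b)] over $B^\circ$, the stable map with its $G$-action is the pull-back of the universal one.
\end{enumerate}
\end{lem}

\begin{proof}
The closure of $B^\circ$ in $\mathfrak{M}$ admits a finite surjection from a scheme \cite[Proposition 2.6]{Vi89}. By Chow's lemma there are then a finite extension $\Omega$ of $k(B^\circ)$ and a projective model $B_1$ of $\Omega$ such that $\Spec\,\Omega\to B^\circ$ extends to $B_1\to\mathfrak{M}$. Enlarge $\Omega$ to a Galois extension, with group $G$. Replace $B_1$ by the normalization of the closure of $\Spec\,\Omega$ in the product of the conjugate models. Now $G$ acts on the normal scheme $B_1$ over $\overline B$.

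Let $\cC_1\to B_1$ be the resulting stable map. For $\gamma\in G$, there is a unique isomorphism between $\cC_1$ and $\gamma^*\cC_1$ at the generic point. It extends over $B_1$, because the scheme of isomorphisms is finite over $B_1$ and $B_1$ is normal. By uniqueness, these isomorphisms define an action of $G$ on $\cC_1$ which leaves the map to $\overline P$ invariant.

By the flattening theorem \cite[Th\'eor\`eme 5.2.2]{RG71}, there is a blow-up $B\to\overline B$ over which the strict transform $B'$ of $B_1$ is flat. Then $\nu:B'\to B$ is proper, flat and generically finite, hence finite. The group $G$ acts on $B'$. The algebra $(\nu_*\cO_{B'})^G$ is a direct summand of rank one of a vector bundle, so it equals $\cO_B$. These properties are preserved by base change, so we may replace $B$ by a resolution. Let $\cC$ be the pull-back of $\cC_1$. Assertion (b) holds because $B^\circ$ is a fine moduli space of objects without automorphisms.
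\end{proof}

\subsection{The curves contained in $T$}

We write $\ev_1,\ev_2$ also for the evaluation maps on $B$. Let $\pi:\cC\to B'\to B$ be the composite. It is flat and projective, so there is a closed subscheme $M\subset B$ which represents the condition that $\varphi$ factors through $T$ after base change. Since $\nu$ is faithfully flat, $\ev=(\ev_1,\ev_2)$ maps $M$ to $T\times T$.

Let $B_P\supset M$ be the open subset of $B$ over which $\varphi$ takes values in $P$. On $B_P$ consider the effective Cartier divisors
\[
D_V=\{\ev_1^*v=0\},\qquad D_W=\{\ev_1^*u=0\},\qquad B_0=D_V+D_W=\{\ev_1^*\varepsilon=0\}.
\]
Over $B_P$, the function $\varphi^*\varepsilon$ descends to $B'$, so it equals $\pi^*\ev_1^*\varepsilon$. Therefore $\varphi$ maps $\pi^{-1}(B_0)$ to $P_0$, and $M$ is a closed subscheme of $B_0$. Let $I$ be its ideal in $B_0$.

\begin{lem}\label{lem:bundle}
The sheaf $\cE=(\pi_*\varphi^*\cN)^G$ on $M$ is locally free and its formation commutes with base change. There is a canonical surjection $\cE^\vee\to I/I^2$.
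\end{lem}

\begin{proof}
By Lemma \ref{lem:normal}, the bundle $\varphi^*\cN$ is globally generated. It thus has no $H^1$ on the fibers of $\cC\to B'$ over $M$, which are curves of genus zero. As $\nu$ is finite and flat, $\cF=\pi_*\varphi^*\cN$ is locally free and commutes with base change. Moreover, $\pi_*(\varphi^*\cN\otimes\pi^*\mathcal{Q})=\cF\otimes\mathcal{Q}$ for every coherent sheaf $\mathcal{Q}$ on $M$. The sheaf $\cE$ is a direct summand of $\cF$, which gives the first assertion.

By the definition of $M$ and the flatness of $\pi$, pulling back functions maps $\varphi^*J$ to $\pi^*I$. Restricting to $\pi^{-1}(M)$, we get a $G$-invariant homomorphism $\varphi^*(J/J^2)\to\pi^*(I/I^2)$. This is an invariant section of $\cF\otimes I/I^2$, that is, a homomorphism $\cE^\vee\to I/I^2$. Let $I'/I^2$ be its image. The section vanishes in $\cF\otimes I/I'$, so $\varphi^*J$ maps into $\pi^*I'$. Hence $\varphi$ factors through $T$ over the subscheme defined by $I'$, and $I'=I$.
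\end{proof}

Taking invariants is what allows us to work on $B$. Working on $B'$ would multiply all the degrees below by the order of $G$.

From now on, we replace $M$ by the union of its connected components on which $\cE$ has rank $r$. Let $\sigma$ be the Gysin map of \S\ref{subsec:gysin} for $M\subset B_0$. By \eqref{eq:dim} we obtain classes
\[
\sigma[D_V]\in\CH_{n+2}(M\cap D_V),\qquad\sigma[D_W]\in\CH_{n+2}(M\cap D_W).
\]
The proper morphism $\ev$ maps $M\cap D_V$ to $V\times T$ and $M\cap D_W$ to $W\times T$.

\begin{lem}\label{lem:count}
On the open subset $O=\{(y,y')\in W^\circ\times T:\ y\neq y'\}$ of $W\times T$, the class $\ev_*\sigma[D_W]$ restricts to $[M^\circ]$.
\end{lem}

\begin{proof}
Consider a geometric point of $\mathfrak{M}$ whose image lies in $T$ and whose marked points map to $(y,y')\in O$. It has degree zero on $\cO_\Gamma(0,0,1)$, so its connected image lies in the fiber of $\rho:T\to\PP^l$ through $y$. This fiber is a smooth rational curve in the prescribed numerical class. Hence one component of the source maps isomorphically onto it, and all the others are contracted. By stability, a contracted tree would carry both marked points, which is impossible as $y\neq y'$. So the stable map belongs to $M^\circ$.

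Perform the constructions of this subsection with the universal curve over $B^\circ$ and the trivial group. This gives a closed subscheme $M^\natural\subset B_0^\circ$ with a bundle $\cE^\natural$. By the first paragraph, $M^\natural\cap\ev^{-1}(O)$ has the same points as $M^\circ$. Its tangent spaces have dimension $h^0(C,\cN_{C/W})+2=n+2$, so it equals $M^\circ$ as a scheme. It is smooth of codimension $r$ in $B_0^\circ$, and $\cE^\natural$ has rank $r$ on it. The corresponding Gysin map thus sends $[B_0^\circ]$ to $[M^\circ]$ over $O$.

By Lemma \ref{lem:flat} and the first paragraph, $M\cap\ev^{-1}(O)=g^{-1}(M^\circ)$. On this scheme $\cE=(\nu_*\nu^*g^*\cE^\natural)^G=g^*\cE^\natural$, compatibly with the surjections onto the conormal sheaves. Over $B^\circ$ we have $D_W=g^*B_0^\circ$, and $g_*[D_W]=[B^\circ_0]$ because $g$ is birational. The lemma follows, since Gysin maps commute with $g_*$.
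\end{proof}

\begin{lem}\label{lem:equiv}
Let $b$ be any point of $M$, with residue field $\kappa$. The $\kappa$-points $\ev_1(b)$ and $\ev_2(b)$ have the same class in $\CH_0(T_\kappa)$.
\end{lem}

\begin{proof}
As $B$ is smooth, the $\kappa$-point $b$ extends to a morphism $\Spec\,\kappa[[\tau]]\to B$ whose generic point lies over $B^\circ$. This generic point is a projective line embedded in $\overline P_{\kappa((\tau))}$ with two rational points, which are rationally equivalent on it. Let $\Sigma$ be the closure of this curve in $\overline P_{\kappa[[\tau]]}$. It is contained in the image of $\cC\times_B\Spec\,\kappa[[\tau]]$, which is closed. So the special fiber of $\Sigma$ is supported in $T_\kappa$. It remains to apply the specialization homomorphism of $\Sigma$.
\end{proof}

\subsection{The Lefschetz theorem}

We now require the second marked point to lie on $E$. Put
\[
\Theta_V=\ev_*\bigl(\ev_2^*E\cdot\sigma[D_V]\bigr),\qquad\Theta_W=\ev_*\bigl(\ev_2^*E\cdot\sigma[D_W]\bigr).
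\]
These are classes of dimension $n+1$ on $V\times E$ and $W\times E$. We regard them as correspondences from $V$ to $W$ and from $W$ to $W$. Let $i:X\hookrightarrow V$ and $j:X\hookrightarrow W$ be the inclusions.

\begin{prop}\label{prop:theta}
The following hold:
\begin{enumerate}
\item[(a)] $i^!\Theta_V=j^!\Theta_W$ in $\CH_n(X\times W)$;
\item[(b)] $(\Theta_W)_*$ is the identity of $\CH_0(W)$;
\item[(c)] the generic fiber of $\Theta_V$ is a zero-cycle of degree one.
\end{enumerate}
\end{prop}

\begin{proof}
The divisor $X$ is cut out by $u$ on $V$ and by $v$ on $W$. The projection formula and the compatibility of $\sigma$ with Cartier divisors give
\[
i^!\Theta_V=\ev_*\bigl(\ev_2^*E\cdot\sigma(D_W\cdot[D_V])\bigr),\qquad
j^!\Theta_W=\ev_*\bigl(\ev_2^*E\cdot\sigma(D_V\cdot[D_W])\bigr).
\]
The classes $D_W\cdot[D_V]$ and $D_V\cdot[D_W]$ are equal on $D_V\cap D_W$ \cite[Theorem 2.4]{Fu98}. This proves (a).

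By Lemmas \ref{lem:count} and \ref{lem:cap}(b), the restriction of $\Theta_W$ over $W^\circ\setminus E=S^\circ\times\A^1$ is the graph of $(s,t)\mapsto(s,\infty)$. So its generic fiber is a rational point, joined to the generic point of $W$ by a projective line. Thus $\Theta_W$ has the same generic fiber as the diagonal, and (b) follows from \S\ref{subsec:corr}.

In particular, $\mathrm{pr}_{1*}\Theta_W=[W]$. Write $\mathrm{pr}_{1*}\Theta_V=d[V]$. Pushing (a) forward to $X$ gives $d[X]=[X]$, so $d=1$.
\end{proof}

\begin{proof}[Proof of Theorem A]
The hypotheses are stable under field extension, so we may take $K=k$. By Proposition \ref{prop:theta}(a) and (b),
\[
p_*\circ(\Theta_V)_*\circ i_*=p_*\circ(\Theta_W)_*\circ j_*=p_*\circ j_*=\mathrm{id}
\]
on $\CH_0(X)$. Hence $i_*$ is injective.

Let $F=k(V)$, let $\eta$ be the generic point of $V$, and let $U=V\setminus X$, which is open in $T$. Restrict a cycle representing $\ev_2^*E\cdot\sigma[D_V]$ to the fiber of $\ev_1$ over $\eta$. We obtain a zero-cycle $\sum n_b[b]$, where each $b$ is a point of $M$ with $\ev_1(b)=\eta$ and $\ev_2(b)\in E$. By Proposition \ref{prop:theta}(c),
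\[
\sum n_b\,[\kappa(b):F]=1 .
\]
As $E\cap U=\emptyset$, Lemma \ref{lem:equiv} shows that $[\eta]=0$ in $\CH_0(U_{\kappa(b)})$. Pushing forward gives $[\kappa(b):F]\,[\eta]=0$ in $\CH_0(U_F)$. Summing with the coefficients $n_b$ gives $[\eta]=0$ in $\CH_0(U_F)$.

By the localization sequence, the class of $\eta$ in $\CH_0(V_F)$ comes from a zero-cycle on $X_F$. Let $\Xi\in\CH_{n+1}(V\times X)$ be its closure. The image of $\Xi$ in $V\times V$ has the same generic fiber as the diagonal. So $i_*\circ\Xi_*$ is the identity of $\CH_0(V)$, and $i_*$ is surjective.
\end{proof}

\section{\label{sec:4}Application: cylinders in complete intersections and del Pezzo varieties}

\subsection{\label{subsec:deform}Affine deformations of the cone}

Give the variables $x_0,\ldots,x_{n+c}$ positive weights, and let $F_1,\ldots,F_c$ be weighted homogeneous polynomials over $k$. Assume that, outside the origin, the cone $\{F_1=\cdots=F_c=0\}$ is smooth of codimension $c$ and $\GG_m$ acts freely on it. For $n\geq1$, the quotient is a smooth projective variety $X$ of dimension $n$ with an ample line bundle $H=\cO_X(1)$.

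A \emph{deformation} over an extension $K$ of $k$ is a system of polynomials
\[
\Phi_j=F_j+(\text{terms of lower weighted degree})\in K[x_0,\ldots,x_{n+c}].
\]
Suppose that $0$ is not a critical value of $\Phi=(\Phi_1,\ldots,\Phi_c)$, and let $U=\{\Phi=0\}$. Homogenize the $\Phi_j$ with a new variable $w$ of weight one. Outside the origin, the resulting cone is smooth with a free $\GG_m$-action. Along $w=0$ this follows from the assumption on the $F_j$, and the locus $w\neq0$ is $U\times\GG_m$. The quotient is a smooth complete intersection $V$ over $K$. It contains $X_K=\{w=0\}$ with normal bundle $H$, and $V\setminus X_K=U$. Theorem A therefore gives:
\begin{equation}\label{eq:vanish}
\text{if $X$ contains an $H$-polar $\GG$-cylinder, then }\CH_0(U)=0 .
\end{equation}
In the next statement, linear and quadratic parts refer to the ordinary degree.

\begin{prop}\label{prop:node}
Suppose that there is a deformation $\Phi$ with $\Phi(0)=0$ such that:
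\begin{enumerate}
\item[(a)] the linear parts $\ell_2,\ldots,\ell_c$ of $\Phi_2,\ldots,\Phi_c$ are independent;
\item[(b)] $\Phi_1$ has no linear part, and its quadratic part $q$ is anisotropic on $\Lambda=\{\ell_2=\cdots=\ell_c=0\}$.
\end{enumerate}
Then $X$ contains no $H$-polar $\A^1$-cylinder and no $H$-polar $\GG_m$-cylinder.
\end{prop}

\begin{proof}
Choose a nonzero $y_0\in\Lambda(K)$ and put $a=q(y_0)\neq0$. Let $R=K[[\tau]]$. The set $(a\tau^2,0,\ldots,0)+\tau^3R^c$ is Zariski dense in $\A^c_{K((\tau))}$. By generic smoothness, it contains a point $e$ which is not a critical value of $\Phi$. By \eqref{eq:vanish} applied to $\Phi-e$, it suffices to show that $U=\{\Phi=e\}$ has $\CH_0(U)\neq0$.

The substitution $x=\tau y$ gives a model $\mathcal{U}$ of $U$ over $R$, with equations
\[
\tau^{-2}\bigl(\Phi_1(\tau y)-e_1\bigr)=0,\qquad\tau^{-1}\bigl(\Phi_j(\tau y)-e_j\bigr)=0\quad(j\geq2).
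\]
Its special fiber is the affine quadric $U_0=\{y\in\Lambda:\ q(y)=a\}$. The Jacobian matrix has rank $c$ at $y_0$, so $y_0$ lifts to an $R$-point of $\mathcal{U}$ by Hensel's lemma.

The quadric at infinity of $U_0$ is anisotropic, so all its closed points have even degree. The degree modulo $2$ is therefore well defined on $\CH_0(U_0)$. The composite $\CH_0(U)\to\CH_0(U_0)\to\ZZ/2$ with the specialization homomorphism sends the lift of $y_0$ to $1$.
\end{proof}

\subsection{Complete intersections}

\begin{proof}[Proof of Theorem B]
Since $n\geq3$, we have $\Pic(X)=\ZZ H$. So $X$ contains an $H$-polar $\GG$-cylinder, and this remains true over every extension of $k$.

(i) If $\deg F_1\geq3$, then Proposition \ref{prop:node} applies over $k(t_0,\ldots,t_{n+c})$ to
\[
\Phi_1=F_1+\sum_it_ix_i^2,\qquad\Phi_j=F_j+x_j\quad(j\geq2).
\]
This is a contradiction, and the same argument applies to each $F_j$.

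(ii) Let $q=F_1+\chi_2F_2+\cdots+\chi_cF_c$. Over $k(\chi)$, the variety $X$ is defined by $q,F_2,\ldots,F_c$. Write $q$ as the orthogonal sum of a zero form of dimension $s$, of $m$ hyperbolic planes and of an anisotropic form $q_0$. It vanishes on a subspace of dimension $s+m$.

Suppose that $s+m\leq c-1$. Over $k(\chi,t_1,\ldots,t_m)$, the $i$-th hyperbolic plane contains a vector of value $t_i$. So $q$ restricts to the anisotropic form $q_0\perp\langle t_1,\ldots,t_m\rangle$ on a subspace of codimension $s+m$. Inside it, choose a subspace $\{\ell_2=\cdots=\ell_c=0\}$ of codimension $c-1$ in the whole space. Proposition \ref{prop:node} applied to $\Phi_1=q$ and $\Phi_j=F_j+\ell_j$ gives a contradiction. Hence $q$ vanishes on a $c$-dimensional subspace.

This subspace is a linear $\PP^{c-1}$ over the generic point of the space $\PP^{c-1}$ of quadrics through $X$. Let $\Pi\subset\PP^{c-1}\times\PP^{n+c}$ be its closure, and let $\zeta,h$ be the two hyperplane classes. Then $\dim\Pi=2c-2$ and $\int_\Pi\zeta^{c-1}h^{c-1}=1$. Let $\mathcal{K}$ be the kernel of the tautological surjection $\cO^c\to\cO(\zeta)$. It has rank $c-1$ and total Chern class $(1+\zeta)^{-1}$. On $\Pi$, the vector $(F_1,\ldots,F_c)$ is a section of $\mathcal{K}(2h)$ whose zero scheme maps to $X$. The push-forward to $X$ of its localized top Chern class is a $(c-1)$-cycle of degree
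\[
\int_\Pi c_{c-1}\bigl(\mathcal{K}(2h)\bigr)h^{c-1}\equiv\int_\Pi\zeta^{c-1}h^{c-1}\equiv1\pmod2 .
\]

(iii) Take the deformation $\Phi_j=F_j-e_j$ over $K_0=k(e_1,\ldots,e_c)$, and let $V$ be the associated smooth projective variety. Its function field is $k(x)=k(x_0,\ldots,x_{n+c})$. By Theorem A,
\[
\CH_0(V_{k(x)})=\CH_0(X_{k(x)})=\CH_0(X).
\]
So the generic point of $V$ is rationally equivalent to a zero-cycle defined over $K_0$. By \S\ref{subsec:corr}, the degree map of $V$ is then an isomorphism over every extension of $K_0$. For any extension $K$ of $k$, Theorem A now yields $\CH_0(X_K)=\CH_0(X_{K(e)})=\CH_0(V_{K(e)})=\ZZ$.
\end{proof}

\subsection{Fano varieties of index at least $n-1$}

\begin{proof}[Proof of Theorem C]
The implications (a) $\Rightarrow$ (b) $\Rightarrow$ (c) are clear. By the classification of Kobayashi--Ochiai, Fujita and Iskovskikh \cite[Chapter 3]{IP99}, $X_{\overline k}$ is a projective space, a quadric, or a del Pezzo variety of degree $d=H^n\leq5$. The section ring of $H$ is defined over $k$, and the degrees of its minimal generators and relations do not change under field extension. So in the first two cases, $X$ is a projective space or a quadric over $k$. For $d=1,2,3,4$, it is respectively a sextic in $\PP(1^n,2,3)$, a quartic in $\PP(1^{n+1},2)$, a cubic, or an intersection of two quadrics over $k$.

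(c) $\Rightarrow$ (d). Suppose that $d\leq2$, and let $y$ be the variable of largest weight. After scaling and completing the square, the equation of $X$ is $y^2+F'(x)$, where $x$ denotes the remaining variables. Every monomial of $F'$ has ordinary degree at least three, and each $x_i^2$ has smaller weighted degree than $F'$. Proposition \ref{prop:node} applied to $y^2+F'(x)+\sum t_ix_i^2$ excludes these cases. Cubics are excluded by Theorem B(i). By Theorem B(ii), a quadric satisfying (c) has a $k$-point. By Theorem B(ii) and Lemma \ref{lem:Amer}, an intersection of two quadrics satisfying (c) contains a line over $k$.

(d) $\Rightarrow$ (a). Projective space contains $\A^n$, and so does a quadric with a $k$-point, by stereographic projection. Let $d=5$, so that $n\leq6$. For $n=3$, the variety $X$ contains an $\A^2$-cylinder by the main theorem of \cite{DK19}. By \cite[Theorem 1]{DKM}, it contains $\A^n$ if $n\in\{4,5\}$, and also if $n=6$ and $X(k)\neq\emptyset$. The last condition holds, since a general member of $|H|$ is a quintic fivefold over $k$.

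For two quadrics we use the classical projection from a line, as in \cite{PZ16,ST25} over closed fields. Choose coordinates $(y_1,y_2,z_0,\ldots,z_n)$ in which the line is $\{z=0\}$. Then
\[
F_j=L_{j1}(z)y_1+L_{j2}(z)y_2+Q_j(z),\qquad j=1,2,
\]
with $L_{ji}$ linear and $Q_j$ quadratic. Put $\delta=L_{11}L_{22}-L_{12}L_{21}$. The projection identifies $X\setminus\{\delta=0\}$ with $\PP^n\setminus\{\delta=0\}$.

Since $X$ is smooth along the line, the two linear forms $L_{j1}y_1+L_{j2}y_2$ in $z$ are independent for every nonzero $y\in\overline k{}^2$. In particular, $L_{11}$ and $L_{21}$ are independent. Their span cannot contain both $L_{12}$ and $L_{22}$. Otherwise the determinant of the two forms in this basis would be a binary quadratic form in $y$ with no nontrivial zero over $\overline k$. So there is a $k$-point of $\PP^n$ at which $L_{11}=L_{21}=0$ and $(L_{12},L_{22})\neq0$. It is a smooth point of $\{\delta=0\}$. In suitable coordinates we thus have $\delta=z_0z_1+\delta'(z_2,\ldots,z_n)$, and $\{z_0\delta\neq0\}$ is isomorphic to $\GG_m\times\A^{n-1}$.
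\end{proof}

\begin{cor}\label{cor:curve}
Let $f:\mathcal{X}\to C$ be a Mori Fiber Space over a curve, defined over an algebraically closed field. Suppose that its general fibers are smooth Fano varieties of Picard number one, of dimension $n\geq4$ and of index at least $n-1$. If these fibers are del Pezzo varieties of degree at most three, then $f$ has no vertical cylinder. In all other cases it has a vertical $\A^{n-1}$-cylinder.
\end{cor}

\begin{proof}
The function field $K$ of $C$ is a $C_1$-field. Its Brauer group vanishes, so the generic fiber satisfies the hypotheses of Theorem C. Quadrics of positive dimension over $K$ have rational points. The field $K(t)$ is $C_2$, so its anisotropic quadratic forms have dimension at most four. A form $F_1+tF_2$ in $n+3\geq7$ variables therefore vanishes on a two-dimensional subspace. By Lemma \ref{lem:Amer}, every intersection of two quadrics of dimension $n$ over $K$ contains a line. We conclude by Theorem C.
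\end{proof}

\begin{example}\label{exa:real}
Let $X\subset\PP^6_{\mathbb{R}}$ be the smooth fourfold defined by
\[
x_1^2+\cdots+x_6^2=x_0^2,\qquad x_1^2+2x_2^2+3x_3^2=x_4^2+2x_5^2+3x_6^2 .
\]
Its real locus is homeomorphic to $S^2\times S^2$. By \cite{HKT22}, a smooth real intersection of two quadrics in $\PP^6$ with nonempty connected real locus is rational over $\mathbb{R}$, so $X$ is rational. Moreover, $X_{\mathbb{C}}$ contains $\GG_m\times\A^3$. But the first quadric contains no real line. By Theorem C, the variety $X$ contains no cylinder over $\mathbb{R}$.
\end{example}

\end{document}
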